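\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bB}{\mathbf B}

\title[Traces and measure rigidity]{Traces on crossed products by abelian groups of large rank and Furstenberg's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Christensen and Thomsen, \cite{CT}, have shown that the extremal KMS states, and in particular the extremal traces, on a crossed product by a discrete abelian group are labelled by an extremal conformal trace on the coefficient algebra together with a character. What remains is to find the traces on the coefficient algebra, and the best known instance of this problem is a conjecture of Furstenberg, \cite{F}. It says that Lebesgue measure is the only non-atomic probability measure on the circle which is invariant under multiplication by two multiplicatively independent integers. The translation into traces can be found in \cite{HW} and \cite{BS}, and Laca and Warren met the analogous question in their study of KMS states, \cite{LW}. The central result is still the theorem of Rudolph, \cite{R}, extended by Johnson, \cite{J}, from coprime to arbitrary independent multipliers. It says that an ergodic measure other than Lebesgue measure has zero entropy, so that most of its mass is covered by $e^{o(N)}$ intervals of length $e^{-N}$. There are effective versions, \cite{BLMV}, \cite{BJ}, and there are results on the complexity and the orbits of zero entropy measures, \cite{CK}, \cite{H}. Einsiedler and Fish removed the entropy hypothesis for semigroups of polynomial growth, \cite{EF}. As far as we know, none of these results lowers $o(N)$ to a smaller power of $N$ for a finitely generated semigroup.

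In this paper we lower it to an arbitrarily small power, under a condition on the rank alone. For every $\varepsilon>0$ there is a number $d$ with the following property: \emph{if $\mu$ is invariant and ergodic under any $d$ multiplicatively independent integers, and $\mu$ is not Lebesgue measure, then all but an arbitrarily small part of its mass is covered by $\exp(N^\varepsilon)$ intervals of length $e^{-N}$ when $N$ is large.} See Theorem \ref{main}. Nothing is assumed about the prime factors of the multipliers. The proof does not use the Rudolph--Johnson theorem. Its arithmetic input is a case of the Subspace Theorem in which the number of exceptional scales is polynomial in the dimension; the bound of Evertse and Ferretti, \cite{EvF}, is exponential. We obtain it from the method of Faltings and W\"ustholz, \cite{FW}, and Evertse's explicit Product Theorem, \cite{E}. See Section \ref{units}. It implies a non-concentration estimate, see Section \ref{windows}. Estimates of a related kind appear in \cite{X}, which we do not use. In Sections \ref{info} and \ref{config} we show that polynomial growth of information produces parallelograms of typical points, an idea reminiscent of the product structure in \cite{EK}. This can be repeated until the typical points contain a cube of any dimension, which is impossible when a Fourier coefficient is non-zero. The rank enters only through an inequality about subspaces of $\ell^1$, Lemma \ref{sqrt}. We end with the consequences for traces and an example. The conjecture itself remains open, and our method says nothing about two multipliers.

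\section{The setting}\label{setting}

Let $q_1,\dots,q_d\ge 2$ be multiplicatively independent integers, $q$ their product and $\Gamma\subseteq\Q_+^*$ the group they generate. Let $P$ consist of $\infty$ and the primes dividing $q$. Set $\cO=\Z[1/q]$ and $X=\big(\prod_{v\in P}\Q_v\big)/\cO$, the dual group of $\cO$. Let $\chi:X\to\T=\R/\Z$ send $\xi+\cO$ to $\xi_\infty+\Z$ when $\xi_p\in\Z_p$ for all primes $p\in P$. Then $\chi$ gives a bijection from the $\Gamma$-invariant probability measures on $X$ to the probability measures on $\T$ invariant under $q_1,\dots,q_d$.

A \emph{window} is a vector $D\in\R^P$, and $\deg D=\sum_vD_v$. The symbols $\le,\vee,\wedge$ and $|\cdot|$ are understood coordinatewise. For a lift $\xi$ of $y\in X$ set $T(\xi)=(-\log|\xi_v|_v)_{v\in P}$. We say that $\xi$ \emph{covers} $D$ when $D\le T(\xi)$, and that $y$ \emph{vanishes on} $D$ when some lift of $y$ covers $D$. Let $X(D)$ be the set of such $y$. We identify $\gamma\in\Gamma$ with the vector $(\log|\gamma|_v)_v$. Then:
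\begin{enumerate}
\item[a)] $X(D)-X(D)\subseteq X(D-(\log2)1_\infty)$.
\item[b)] If two lifts of $y$ cover $D$ and $D'$, and $\deg(D\wedge D')>\log 2$, then the lifts are equal by the product formula. In particular $y$ vanishes on $D\vee D'$.
\item[c)] $\gamma y\in X(D)$ if and only if $y\in X(D+\gamma)$.
\item[d)] $\chi(y)$ is within $e^{-h}$ of $0$ if and only if $y\in X(h1_\infty)$.
\end{enumerate}

The group $\Gamma$ is a lattice in a $d$-dimensional space $V\subseteq\R^P$ of vectors of degree $0$. We give $V$ the norm $\|g\|=\sum_v|g_v|$. Set $r=50$, assume $d\ge r$, and fix an $r$-dimensional subspace $V_0\subseteq V$ containing $q$. Define $\omega,\Omega\in\R^P$ by
\[
\omega_v=\max\{|g_v|:g\in V_0,\ \|g\|\le1\},\qquad \Omega_v=\max\{|g_v|:g\in V,\ \|g\|\le1\}.
\]
Since $q\in V_0$ we have $\omega_v>0$ for all $v$ and $\omega_\infty\ge\frac12$. An Auerbach basis of $V_0$ shows that $1\le\deg\omega\le r$. Set $R=\deg\Omega$.

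\begin{lemma}\label{sqrt} $R\ge\sqrt d$.
\end{lemma}
\begin{proof} This is the usual computation of a $2$-summing norm. Put $|g|_2^2=\sum_vg_v^2/\Omega_v$, so that $\|g\|^2\le R|g|_2^2$. If $f_1,\dots,f_d$ is an orthonormal basis of $V$ for this Euclidean norm, then $\sum_if_{i,v}^2=\max_{|g|_2=1}g_v^2\le R\Omega_v^2$. Hence $d=\sum_v\sum_if_{i,v}^2/\Omega_v\le R^2$.
\end{proof}

A \emph{lateral ball} is a ball in a coset of $V_0$, and the \emph{density} of a set in it is its relative volume. An \emph{$(n,b)$-window at $g\in V$} is a window $D$ with
\[
\deg D\ge n\quad\text{and}\quad|D-g|\le bn\,\omega .
\]
The letter $C$ denotes constants that do not depend on $\Gamma$. Constants implied by $O(\cdot)$ and $o(\cdot)$ may depend on $\Gamma$.

\section{Linear relations between units}\label{units}

For a tuple $u=(u_1,\dots,u_M)$ of positive units in $\cO$ set
\[
h(u)=\sum_{v\in P}\max_i\log|u_i|_v,\qquad\mathcal L(u)=\Big\{c\in\Z^M:\sum_ic_iu_i=0\Big\}.
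\]
We call $u$ \emph{semistable} when $h(u_I)/(|I|-1)\ge h(u)/(M-1)$ for all subtuples $u_I$ with $|I|\ge2$. Let $\mathcal V=\{z\in\Q^M:\sum z_i=0\}$. For a subspace $W\subseteq\mathcal V$ with primitive integral Pl\"ucker vector $(p_J)$ set $H(W)=\max|p_J|$ and
\[
w(W)=\sum_{v\in P}\ \max_{J:\,p_J\ne0}\ \sum_{i\in J}-\log|u_i|_v .
\]
The argument for the first lemma is taken from \cite{EvF}.

\begin{lemma}\label{stable} If $u$ is semistable, then $w(W)\ge h(u)\dim W/(M-1)$.
\end{lemma}
\begin{proof} Up to a multiple of $\dim W$, the term of $w(W)$ at $v$ is an integral of ranks of coordinate projections of $W$. Therefore $w(W+W')+w(W\cap W')\le w(W)+w(W')$, and there is a largest subspace $W_0$ minimizing $w/\dim$. If $b\in W_0^\perp$ has no zero entries, the coordinatewise product $bW_0$ lies in $\mathcal V$ and has the same weight and dimension as $W_0$. So $bW_0\subseteq W_0$. Such $b$ span $W_0^\perp$, which is consequently a unital subalgebra of $\Q^M$. It is then spanned by the indicator functions of the blocks $I$ of a partition. We get $w(W_0)=\sum_Ih(u_I)$ and $\dim W_0=\sum_I(|I|-1)$, and the claim follows.
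\end{proof}

Let $\mathcal E$ be the space of multihomogeneous polynomials on $(\mathbb C^E)^s$ of multidegree $(\Delta_1,\dots,\Delta_s)$. The \emph{index} of $F\in\mathcal E$ at a point is the least value of $\sum_k|a_k|/\Delta_k$ among the derivatives $\partial^aF$ which do not vanish there. Let $Z_\sigma(F)\subseteq(\mathbb P^{E-1})^s$ be the set where the index is at least $\sigma$. We use the following consequence of Theorems 1 and 2 in \cite{E}.

\smallskip\noindent
\textbf{Product Theorem.} \emph{Let $s\ge2$, $2\le E\le Q$ and $\Theta=(sQ)^{10sQ}$. Assume $\Delta_k/\Delta_{k+1}\ge\Theta$ for all $k$. Let $F\in\mathcal E$ be non-zero with integer coefficients bounded by $Y$. Let $Z$ be an irreducible component of both $Z_\sigma(F)$ and $Z_{\sigma+1/(sQ)}(F)$, where $\sigma>0$. Then $Z=Z_1\times\dots\times Z_s$. The degrees of the $Z_k$ and the degree of a field of definition are at most $\Theta$, and the Faltings heights satisfy $\Delta_k\,\mathrm{ht}(Z_k)\le\Theta\big(\sum_j\Delta_j+\log(Y\dim\mathcal E)\big)$.}
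\smallskip

Recall that there are only finitely many subvarieties of bounded degree and height over number fields of bounded degree. Recall also that the Faltings height of a rational linear subspace $W$ is $\log H(W)+O(E\log E)$.

\begin{lemma}\label{index} Let $1\le e<E$ and $Z=Z_1\times\dots\times Z_s$ with $\dim Z_k\ge e$. If $\sigma\ge s(E-e-1)/E+2\sqrt s$, the $F\in\mathcal E$ with $Z\subseteq Z_\sigma(F)$ form a subspace of dimension at most $\frac14\dim\mathcal E$.
\end{lemma}
\begin{proof} In each factor choose coordinates $(x'_k,x''_k)$ such that the cone over $Z_k$ projects dominantly onto the $e+1$ coordinates $x_k'$. Give a monomial the weight $\sum_k\deg_{x_k''}/\Delta_k$. Let $F\neq0$ have index at least $\sigma$ on $Z$, and let $F^*$ be its part of highest weight. Multiply $x_k''$ by $t^{1/\Delta_k}$ and let $t\to0$. We find that $F^*$ has index at least $\sigma$ at $(x',0)$ for a dense set of $x'$. Hence $F^*$ has weight at least $\sigma$. So our subspace meets the span of the monomials of weight less than $\sigma$ trivially. The weight of a random monomial has mean $s(E-e-1)/E$ and variance at most $s$, and Chebyshev's inequality finishes the proof.
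\end{proof}

\begin{prop}\label{roth} Let $Q$ be large in terms of $P$. For all but at most $Q^{20}$ of the numbers $n=1,2,4,8,\dots$ the following holds. If $2\le M\le Q$ and $u$ is a semistable $M$-tuple with $h(u)\le(M-1)n/8$, then $\mathcal L(u)$ contains $M-1$ independent vectors with entries at most $Qe^{n/3}$.
\end{prop}
\begin{proof} Consider first one counterexample $u$ with $n\ge Q^4$. We may take the $u_i$ to be integers without a common factor. Put $E=M-1$ and $h=h(u)$. For $v\in P$ choose an index $i_v$ maximizing $|u_i|_v$. In the coordinates $c_i$, $i\ne i_\infty$, the lattice $\mathcal L(u)$ has determinant $e^h$. Let $1\le\lambda_1\le\dots\le\lambda_E$ be its successive minima in the sup norm, attained by $b_1,\dots,b_E$. Then $\prod\lambda_l\le e^h$, so $\lambda_1\le e^{n/8}$, while $\lambda_E>e^{n/3}$. Hence $\lambda_{e+1}\ge\exp(\delta)\lambda_e$ for some index $e$, where $\delta=n/(5Q)$.

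Map $\mathcal L(u)$ into $\mathcal V$ by $z_i=c_iu_i$, and let $W$ be the span of the images of $b_1,\dots,b_e$. The Pl\"ucker vector of $b_1,\dots,b_e$ is integral and proportional to $(p_J/\prod_{i\in J}u_i)$. By the product formula its largest entry is at least $\exp(w(W))H(W)^{-|P|}$. It is also at most $Q^{2Q}\lambda_1\cdots\lambda_e\le Q^{2Q}\exp(eh/E-\delta/2)$. Lemma \ref{stable} now gives
\begin{equation}\label{bigheight}
\log H(W)\ge\delta/(3|P|).
\end{equation}

Next we adapt the basis, as in Davenport's lemma, \cite{S}. Inductively, subtract from $b_l$ real multiples of $b_1',\dots,b'_{l-1}$ so as to kill the coordinates $j_1,\dots,j_{l-1}$. Call the result $b_l'$, and let $j_l$ be a coordinate where $|b_l'|$ is largest. Each subtraction at most doubles the norm, so $b'_l$ has norm at most $2^{l-1}\lambda_l$. There are lattice vectors $g_l=b'_l+\sum_{k<l}\vartheta_{lk}b_k'$ with $|\vartheta_{lk}|\le\frac12$. They span the same flag as the $b_l$, and the coordinate $j_k$ of $g_l$ is at most $2^E\lambda_{\min(k,l)}$. Set $\sigma_{p,i}=\log|u_i|_p$ for primes $p\in P$ and $\sigma_{\infty,j_k}=\log(u_{j_k}\lambda_k)-\delta1_{k>e}$. For $i\ne i_v$ we then have $|\sigma_{v,i}|\le Qn$ and
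\begin{equation}\label{local}
|z_i(g_l)|_p\le\exp\sigma_{p,i},\qquad|z_i(g_l)|_\infty\le2^E\exp(\sigma_{\infty,i}+\delta1_{l>e}).
\end{equation}
Moreover,
\begin{equation}\label{sumsigma}
\sum_{v\in P}\sum_{i\ne i_v}\sigma_{v,i}=-h+\sum_l\log\lambda_l-(E-e)\delta\le-(E-e)\delta .
\end{equation}

Suppose that more than $Q^{20}$ values of $n$ fail. Put $s=Q^7$, so that $\log_2\Theta^2\le Q^9$. We can choose $s$ counterexamples with the same $M$ and $e$, at scales with $n_1\ge\Theta^2$ and $n_{k+1}\ge\Theta n_k$. Let $\Delta$ be a large power of $2$ and set $\Delta_k=\Delta/n_k$ and $\Delta_*=\sum\Delta_k$. Let $\mathcal E$ be the polynomials of this multidegree on $\mathcal V^s$, and $\mathcal N=\dim\mathcal E\le E^{\Delta_*}$.

For $v\in P$ use the coordinates $z_i$, $i\neq i_v^{(k)}$, in the $k$th factor, and give the monomial $z^a$ the weight $\sum_{k,i}a_{k,i}\sigma^{(k)}_{v,i}$. The mean weight is $m_v=\sum_k(\Delta_k/E)\sum_i\sigma^{(k)}_{v,i}$ and the variance is at most $s(Q\Delta)^2$. So at most $\mathcal N/(8|P|)$ monomials have weight above $m_v+3Q\Delta\sqrt{s|P|}$. We require that these monomials do not occur in $F$, for every $v$. This amounts to at most $\mathcal N/8$ linear equations with integer coefficients bounded by $E^{\Delta_*}$. By the pigeonhole principle there are at least $Y^{3\mathcal N/4}$ integral solutions with coefficients bounded by $Y=E^{4\Delta_*}$.

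Let $F\ne0$ be one of them, and expand it in the bases $g_l^{(k)}$. The coefficients are integers. Consider a monomial whose degree in the variables with $l>e$ is $a_k$ in the $k$th factor. By \eqref{local} and \eqref{sumsigma}, the logarithm of the product over $v\in P$ of the absolute values of its coefficient is at most
\[
\sum_k\delta_k\Big(a_k-\frac{E-e}E\Delta_k\Big)+3|P|^{3/2}Q\Delta\sqrt s+CQ\Delta_* .
\]
This number is non-negative when the coefficient is non-zero. Since $\delta_k\Delta_k=\Delta/(5Q)$, it follows that $F$ has index at least
\[
\sigma=s(E-e)/E-15|P|^{3/2}Q^2\sqrt s-1
\]
on $\prod_k\mathbb P(W_k)$. Choose an increasing chain of irreducible components of the sets $Z_{\sigma-j/(sQ)}(F)$, $0\le j\le sQ$, containing this product. For reasons of dimension two consecutive members coincide. The Product Theorem gives $Z=\prod Z_k\subseteq Z_{\sigma-1}(F)$ with $\mathbb P(W_k)\subseteq Z_k$ and $\mathrm{ht}(Z_k)\le CQn_k/\Theta$. By \eqref{bigheight}, $Z_k\ne\mathbb P(W_k)$, so $\dim Z_k\ge e$.

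The variety $Z$ belongs to a finite set which does not depend on $\Delta$ or $F$. Since $s/E\ge Q^6$, Lemma \ref{index} applies with $\sigma-1$. Each $Z$ therefore accounts for at most $(2Y+1)^{\mathcal N/4}$ of our solutions. This is a contradiction when $\Delta$ is large.
\end{proof}

\section{Windows and non-concentration}\label{windows}

\begin{lemma}\label{merge} There is an integer valued function $\kappa(n)\le\log_2n$, defined for large $n$ and constant on dyadic intervals, with $\sum_k\kappa(2^k)^{-24}<\infty$ and the following property. Let $K\le\kappa(n)$ be a positive integer and let $D_1,\dots,D_{17K}$ be windows with $\deg D_i\ge n$ and $\deg\bigvee_iD_i\le Kn$. Then there is a set $I$ of at least two indices such that, whenever $\xi_i$, $i\in I$, are lifts of one point and $\xi_i$ covers $D_i$, all the $\xi_i$ are equal.
\end{lemma}
\begin{proof} For $2^k\le n<2^{k+1}$ let $\kappa(n)$ be the largest $K\le k$ such that the conclusion of Proposition \ref{roth} holds at $2^k$ with $Q=17K$. At most $O(K^{20})$ values of $k$ have $\kappa(2^k)<K$, which gives the summability.

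Choose positive units $u_i$ with $D_{i,p}-\log p<\log|u_i|_p\le D_{i,p}$ for the primes $p\in P$. Then $\log u_i\le D_{i,\infty}-n+O(1)$, so $h(u)\le Kn\le(17K-1)2^k/8$. Let $I$ minimize $h(u_I)/(|I|-1)$. Then $u_I$ is semistable, and Proposition \ref{roth} applies to it. Write $\xi_i=\xi+a_i$ with $a_i\in\cO$, and let $c$ be one of the vectors provided by the proposition. The element $\sum c_iu_ia_i=\sum c_iu_i\xi_i$ of $\cO$ is integral at every prime and has real absolute value at most $(17K)^2e^{n/3-n+O(1)}<1$. So it is zero. As these $c$ span $\mathcal L(u_I)\otimes\Q$, all the $a_i$ are equal.
\end{proof}

\begin{lemma}\label{pair} Let $g-g'\in V_0$, $s\geq 0$, $n'\ge rs$ and $\|g-g'\|\ge4n'$. There is an $(n',4)$-window at $g$ which lies below $(g\vee g')-s\omega$.
\end{lemma}
\begin{proof} Take $g+\vartheta(g'-g)^+-s\omega$, where $\vartheta\|g'-g\|=2(n'+s\deg\omega)\le4n'$.
\end{proof}

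\begin{lemma}\label{noncon} For $\tau>0$ there is a $\theta(\tau)\in(0,1]$, and for $b\ge4$ there is a $K(\tau,b)$, both independent of $\Gamma$, such that the following holds when $n$ is large and $L\ge K(\tau,b)n$. Let $y\in X$ and let $\bB$ be a lateral ball of radius $L$. Let $Y_0$ be the set of $g\in\bB$ such that $y$ vanishes on some $(n,b)$-window at $g$, and let $Y$ be its $n$-neighbourhood in $\bB$. Then $y$ vanishes on $g+2\theta(\tau)L\omega$ for all $g\in Y$ outside a set of density at most $\tau$.
\end{lemma}
\begin{proof} For $s\ge rb$ let $Z(n,b,s)$ be the set of $g\in\bB$ for which some lift of $y$ covers an $(n,b)$-window at $g$ but no $(sn,4)$-window at $g$. By Lemma \ref{pair}, the points of a $4sn$-separated subset belong to different lifts. Let $2rb\le K\le\kappa(n)$. The $(n,b)$-windows at the points of a lateral ball of radius $Kn/(2r)$ have a join of degree at most $Kn$. By Lemma \ref{merge} such a ball contains fewer than $17K$ of the separated points. Take $K=\lfloor\min(\kappa(n),L/n)\rfloor$ and cover $\bB$ by such balls. We find that the $n$-neighbourhood of $Z(n,b,s)$ has density at most
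\[
C_s\big(\kappa(n)^{1-r}+(n/L)^{r-1}\big).
\]

Let $\theta_0$ be small. Choose $s\in[rb,4r^2b]$ such that the sequence $n_1=sn$, $n_{i+1}=4rn_i$, reaches $H=\theta_0L$. Remove from $Y$ the $n$-neighbourhoods of $Z(n,b,s)$ and of the sets $Z(n_i,4,4r)$ with $n_i<H$. Their total density is at most
\[
C_b\big(\kappa(n)^{1-r}+(n/L)^{r-1}\big)+C\sum_i\kappa(n_i)^{1-r}+C\theta_0^{r-1}.
\]
This is at most $\tau/2$ if we choose first $\theta_0$ in terms of $\tau$, then $K(\tau,b)$, and then $n$ large.

Every remaining point lies in one of the convex sets $\{g\in\bB:g-(b+1)n\omega\le T(\xi)\}$, where $\xi$ covers an $(H,4)$-window at some point of $\bB$. By Lemma \ref{merge} there are at most $C/\theta_0$ such lifts $\xi$. In a convex subset of $\bB$, the points within $3\theta L$ of the boundary have density at most $C\theta$. At every other point $g$ of the set we have $T(\xi)\ge g+(3\theta L-(b+1)n)\omega$, by the definition of $\omega$. Choose $\theta$ with $C^2\theta/\theta_0\le\tau/2$, and enlarge $K(\tau,b)$ so that $(b+1)n\le\theta L$.
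\end{proof}

\section{Information}\label{info}

Let $\nu$ be a Borel probability measure on $X$. The \emph{information} of $z\in X$ on the window $D$ is
\[
I_z(D)=-\log\nu(z+X(D)).
\]
It increases with $D$. For each $D\in\Z^P$ choose a Borel partition of $X$ in which two points of the same atom differ by an element of $X(D)$, and such that every translate of $X(D-O(1))$ meets $O(1)$ atoms. A maximal separated set provides one. For real $D$ we use the partition of $\lceil D\rceil$. For a family $\cF$ of windows, let $\iota_z(\cF)$ be minus the logarithm of the measure of the joint atom of $z$. Set $\iota_z(\cF'\mid\cF)=\iota_z(\cF\cup\cF')-\iota_z(\cF)$.

In this section $N$ is large and $A$ is a fixed positive power of $N$. All windows have entries bounded by $N^2$, and $N^{1/2}\le n\le N$.

\begin{lemma}\label{good} Outside a set of measure at most $1/N$, the point $z$ is \emph{good} in the following sense. For all windows $D$ and all families $\cF\subseteq\cF'$ of at most $(\log N)^{5r}$ windows,
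\begin{enumerate}
\item[a)] $\iota_z(\cF)\le\sum_{D'\in\cF}I_z(D')+\sqrt A$, and
\item[b)] $\iota_z(D\mid\cF')\le\iota_z(D\mid\cF)+\sqrt A$.
\end{enumerate}
\end{lemma}
\begin{proof} For an atom $Y$ of $D$ put $Y^+=Y+X(\lceil D\rceil-1)$. Then $Y^+\supseteq z+X(D)$ for $z\in Y$, and $\sum_Y\nu(Y^+)=O(1)$. The joint atoms $Y_1\cap\dots\cap Y_M$ of measure less than $e^{-\sqrt A}\prod\nu(Y_i^+)$ have total measure at most $O(1)^Me^{-\sqrt A}$. This gives a) for one family. Similarly, the joint atoms on which b) fails have total measure at most $e^{-\sqrt A}$. After rounding there are only $\exp(O(\log N)^{5r+1})$ families.
\end{proof}

\begin{lemma}\label{standard} Let $z$ be good, $B\ge A$ and $K(\tau,b)\le L/n\le(\log N)^4$. Let $\bB$ be a lateral ball of radius $L$, and $Y$ the set of $g\in\bB$ at which there is an $(n,b)$-window of information at most $B$. Then
\[
I_z(g+\theta(\tau)L\omega)\le2(3L/n)^rB
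\]
for all $g\in Y$ outside a set of density at most $\tau$.
\end{lemma}
\begin{proof} Put $M=(3L/n)^r$. Choose a maximal $n$-separated subset of $Y$, and such a window at each of its points. There are at most $M$ of them, so the joint atom of $z$ has measure at least $e^{-MB-\sqrt A}$. The sets $z+X(D)$ with $D$ integral and $I_z(D)>2MB$ have total measure at most $N^{O(1)}e^{-2MB}$. Hence there is a $z'$ in the joint atom which lies in none of them. Apply Lemma \ref{noncon} to $y=z'-z$.
\end{proof}

\begin{lemma}\label{grow} Let $z$ be good, $b\ge4$ and $rbn\le n'=O(n)$. Let $\Xi\ge0$ have degree at most $bn$. Let $\bB$ be a lateral ball of radius $N$. Assume that for $w$ in a subset $\mathcal W\subseteq\bB$ we are given $B(w)\ge A$ and a window $D(w)$ with
\[
\deg D(w)\ge n,\quad w-bn\omega\le D(w)\le w+bn\omega+\Xi,\quad I_z(D(w))\le B(w).
\]
Let $J'(w)$ be the least information of an $(n',4)$-window at $w$, or $N$ if this is smaller. Then the average over $\bB$ of $1_{\mathcal W}\big(\log J'-\log B-2\log(n'/n)\big)^+$ is at most
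\[
C+C\kappa(n)^{-24}\log N+O\big(n(\log N)^2/N\big).
\]
\end{lemma}
\begin{proof} Let $C(n'/n)^2\le K\le\kappa(n)$, and call $w\in\mathcal W$ bad when $J'(w)>18KB(w)$. Using an Auerbach basis of $V_0$, divide $\bB$ into cubes of diameter at most $Kn/(2r)$, apart from a part of density $O(Kn/N)$. Divide each cube into cosets of a $\sqrt Kn$-separated lattice, each having at least $K^{r/2}/C$ points. The windows belonging to one cube have a join of degree at most $Kn$.

Suppose that a coset contains $17K$ bad points, and let $I$ be the subset given by Lemma \ref{merge}. Let $w\in I$ have the largest $B(w)$, and let $w'$ be another point of $I$. If $z'$ is in the joint atom of $z$ for the windows indexed by $I$, a single lift of $z'-z$ covers $D(w)$ and $D(w')$. It therefore covers the $(n',4)$-window at $w$ given by Lemma \ref{pair}. By Lemma \ref{good} this window has information at most $18KB(w)$, a contradiction.

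So the bad points have density at most $CK^{-24}+O(Kn/N)$. Sum over dyadic values of $K$, and use $\log J'\le\log N$ for the remaining points.
\end{proof}

\section{Configurations}\label{config}

Fix $\varepsilon\in(0,1)$ and set
\[
\tau=\varepsilon/30,\qquad\theta=\theta(\tau/4),\qquad b_0=5/\theta,\qquad\rho=100/\theta .
\]
Choose a complement $V_1$ of $V_0$ in $V$, and $\sigma\in(0,1)$ so small that $\sigma\Omega\le\theta\omega/2$. Let
\[
\Sigma(N)=\{g_0+g_1:g_i\in V_i,\ \|g_0\|\le N,\ \|g_1\|\le\sigma N\}.
\]
Fix also $a>0$ and a complex number $\zeta$ of modulus $1$. For $x\in X$ let $M_t(x)$ be the average of $e^{2\pi i\chi(\gamma x)}$ over the $\gamma\in\Gamma$ with $\|\gamma\|\le t$, and put
\[
\beta_t(x)=(a-\operatorname{Re}\zeta M_t(x))^+ .
\]

A \emph{configuration of order $m$ and exponent $\alpha$} consists of a sequence $N\to\infty$ and, for each $N$, a probability measure $\nu$ on $X$, points $y_1,\dots,y_m\in X$ and a number $t=N^{o(1)}$, subject to three conditions. Write $y_S=\sum_{i\in S}y_i$ and $\varphi(z,\gamma)=\sum_{S\subseteq\{1,\dots,m\}}\beta_t(\gamma(z+y_S))$.
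\begin{enumerate}
\item[(C1)] The average of $\int\varphi(z,\gamma)\,d\nu(z)$ over $\gamma\in\Gamma\cap\Sigma(N)$ tends to $0$.
\item[(C2)] For each $i$, the point $y_i$ vanishes on no window $g+H_i\omega$ with $g\in\Sigma(N)$. Here $H_i=o(N)$ for $i<m$, and $H_m\le\theta N$.
\item[(C3)] $I_z(g+\theta N\omega)\ge N^\alpha$ for $\nu$-almost all $z$ and all $g\in\Sigma(N)$.
\end{enumerate}
The window $\theta N\omega$ has $e^{O(N)}$ atoms, so (C3) forces $\alpha\le1$.

\begin{lemma}\label{cube} There are no configurations of sufficiently large order.
\end{lemma}
\begin{proof} Consider a configuration of order $m+1$. By (C1) there is a $z$ such that, for every $S$, the average of $\operatorname{Re}\zeta e^{2\pi i\chi(\gamma(z+y_S))}$ over $\Gamma\cap\Sigma(N)$ is at least $a-o(1)$. Averaging over $S\subseteq\{1,\dots,m\}$ we find that the average of $\prod_{i\le m}|\cos\pi\chi(\gamma y_i)|$ is at least $a-o(1)$.

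Let $h$ be a large constant, independent of $m$. If $\chi(\gamma y_i)$ is within $e^{-h}$ of $0$, then $y_i$ vanishes on $\gamma+h1_\infty$. This is an $(h,4)$-window at every point of a fundamental cell at $\gamma$. By Lemma \ref{noncon} and (C2), this happens for a proportion at most $a/8+o(1)$ of the $\gamma$, for each $i\le m$. So outside a proportion $a/4+o(1)$, at least half of the factors are at most $\cos(\pi e^{-h})$. Hence $a\le a/4+\cos(\pi e^{-h})^{m/2}$, which bounds $m$.
\end{proof}

We will show that when $d$ is large the order can be increased at almost no cost in the exponent. We need some more constants, all depending only on $\varepsilon$. Let $\tau_1=\tau/C$, with $C$ as in the proof of Lemma \ref{potential} below, and set
\[
\theta_1=\theta(\tau_1/2),\quad K_1=\max(K(\tau_1/2,b_0),2b_0),\quad\tau_2=(\tau\tau_1/8)^2,\quad L_2=\lceil1/\tau_2\rceil .
\]
At scale $n$ we write $L=K_1n$ and $\Lambda=\theta_1L$. Set $R_1=2rK_1R$.

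Until Proposition \ref{none} we consider a fixed configuration of order $m$ and exponent $\alpha\ge\varepsilon/2$, and a number $0<\lambda<\varepsilon/4$. Put
\[
A=N^{\alpha-\lambda},\qquad A^+=N^\alpha/(\log N)^{4r}.
\]
The \emph{scales} are the numbers $n=N^{1-\lambda}R_1^k\le N/(\log N)^3$, $k\geq 0$. Probabilities refer to $z$ distributed by $\nu$ and $w$ uniform in $\Sigma(N)$.

\begin{lemma}\label{clean} There is a function $\psi(N)\to\infty$ such that at every scale $n$, with probability at least $1-\tau/4-o(1)$, the pair $(z,w)$ is \emph{clean} in the following sense. The point $z$ is good, the average of $\varphi(z,\gamma)$ over $\|\gamma-w\|\le4L$ is $o(1)$, and no $y_i$ vanishes on a window $g+(n/\psi)\omega$ with $\|g-w\|\le4L$.
\end{lemma}
\begin{proof} The condition on $\varphi$ holds with probability $1-o(1)$ by (C1) and Markov's inequality. For constant $\psi$ the windows in question are $(n/\psi,b)$-windows at $w$, with $b=O(\psi)$. By Lemma \ref{noncon} and (C2), $y_m$ vanishes on one of them with probability at most $\tau/4$, and the other $y_i$ with probability $o(1)$. Let $\psi$ grow slowly.
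\end{proof}

Consider $c\in V$ and vectors $g_v\in V$, $v\in J\subseteq P$, with $\|g_v\|\le\Lambda/(10\rho)$. They determine the windows
\[
D_0=c+\Lambda\omega,\quad H_v=D_0\vee(c+|g_v|),\quad H_v^-=D_0\vee(c+\tfrac12|g_v|),\quad H_v^+=D_0\vee(c+\rho|g_v|).
\]
We say that these data \emph{split} $z$ when there are a family $\cF$ consisting of $D_0$ and some of the $H_v$, a set $U\subseteq J$ with at most $20$ elements, an index $j\in J$ and a number $G\in[A/|P|,N^2]$ such that
\begin{equation}\label{split}
\iota_z(H_j\mid\cF)\le G,\qquad\iota_z(H_U\mid\cF)\ge5G,\qquad\iota_z(H_j^-\mid\cF\cup H_U^+)\ge A/|P| .
\end{equation}
Here $H_U=\{H_i:i\in U\}$, and similarly for $H_U^+$. The pair $(z,w)$ is \emph{split} at scale $n$ when $z$ is split by such data with $\|c-w\|\le2L$.

\begin{lemma}\label{greedy} Let $z$ be good and $A\le B\le N^{3/2}$. Assume that all the windows $c\pm\rho g_v+\Lambda\omega$ have information at most $B$. If the data do not split $z$, then $I_z(\bigvee_vH_v^-)\le100B$.
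\end{lemma}
\begin{proof} The two windows with index $v$ overlap in the sense of b) in Section \ref{setting}, and their join lies above $H_v^+$. By Lemma \ref{good}, $\iota_z\le3B$ on each of $D_0$, $H_v$ and $H_v^+$.

Start with $\cF=\{D_0\}$ and let $G=\max_v\iota_z(H_v\mid\cF)$. Suppose that $G\ge A/|P|$ and that no set $U$ of at most $20$ indices has $\iota_z(H_U\mid\cF)\ge5G$. Add $20$ of the $H_v$ to $\cF$, each time one that increases $\iota_z$ the most. One of the increments is less than $G/4$, so by Lemma \ref{good} the new value of $G$ is at most $G/3$. Repeat as long as possible. In the end $\iota_z(\cF)\le3B+\frac{15}2\cdot3B\le26B$.

If now $G<A/|P|$, adding all the $H_v$ costs at most $2B$. Otherwise there is a set $U$ with $\iota_z(H_U\mid\cF)\ge5G$. Adding $H_U^+$ costs at most $61B$. As the data do not split $z$, adding all the $H_v^-$ then costs at most $2B$. All our windows lie above $D_0$, so two points in the same joint atom differ by an element vanishing on the join.
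\end{proof}

Let $J_n(z,w)$ be the least information of an $(n,b_0)$-window at $w$, truncated to the interval $[A,A^+]$. Let $\Phi(n)$ be the expectation of $\log J_n$, and $\pi(n)$ the probability that $(z,w)$ is split at scale $n$.

\begin{lemma}\label{potential} Assume that $d$ is large in terms of $\varepsilon$. For consecutive scales $n$ and $R_1n$,
\[
\Phi(R_1n)-\Phi(n)\le(3\tau+2\pi(n))\log R_1+\mathrm{err}(n),
\]
where the errors add up to $o(\log N)$ over all scales.
\end{lemma}
\begin{proof} Fix a good $z$ and put $F(g)=I_z(g+\Lambda\omega)$. We may ignore the $w$ with $J_n(w)=A^+$.

Call $w$ \emph{ordinary} when the points $w'$ with $J_n(w')\le J_n(w)$ have density at least $\tau_1$ in the lateral ball of radius $L$ around $w$. Divide each coset of $V_0$ into cubes of diameter $L$. In each cube the points which are not ordinary have proportion at most $C\tau_1/2=\tau/2$. If $w$ is ordinary, Lemma \ref{standard} shows that
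\begin{equation}\label{low}
F(\tilde w)\le B(w):=2(3K_1)^rJ_n(w)
\end{equation}
for a set of $\tilde w$ of density at least $\tau_1/2$ in that ball.

For $v\in P$ choose a unit vector $e^v\in V$ with $|e^v_v|=\Omega_v$, and put $u=\Lambda/(10L_2)$. Choose $v$ at random with probability $\Omega_v/R$, and $k$ uniformly in $\{1,\dots,L_2\}$. Let $p(c,x)$ be the probability that both values $F(c\pm kue^v)$ are at most $x$. Call $\tilde w$ \emph{balanced} when $p(c,F(\tilde w))\ge\tau_2$ for some point $c=\tilde w\pm kue^v$.

Let $\eta$ be the proportion of unbalanced points in $\Sigma(N)$. Choose a random $g\in\Sigma(N)$, a random $v$, and two distinct random points among $g+2iue^v$, $1\le i\le L_2$. By the Cauchy--Schwarz inequality both are unbalanced with probability at least $\eta^2-1/L_2-o(1)$. Write them as $c\pm kue^v$. Up to an error $o(1)$ the midpoint $c$ is uniform and independent of $(v,k)$, and each value of $k$ has probability at most $2/L_2$. When both are unbalanced we have $p(c,x)<\tau_2$, where $x$ is the larger of their $F$-values. For given $c$ this has probability at most $2\tau_2$. Hence $\eta\le2\sqrt{\tau_2}$. By Markov's inequality, outside a proportion $\tau+o(1)$ the point $w$ is ordinary and has a balanced $\tilde w$ satisfying \eqref{low}.

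For such $w$ we obtain a point $c$ with $\|c-\tilde w\|\le\Lambda/10$, a set $J$ with $\sum_{v\in J}\Omega_v\ge\tau_2R$, and vectors $g_v=k_vue^v/\rho$ with $F(c\pm\rho g_v)\le B(w)$. Assume that $(z,w)$ is not split. By Lemmas \ref{greedy} and \ref{good}, the window
\[
D(w)=(\tilde w+\Lambda\omega)\vee\bigvee_{v\in J}H_v^-
\]
has information at most $102B(w)$. We have $w-L\omega\le D(w)\le w+2L\omega+\Lambda\Omega$, and
\[
\deg D(w)\ge\sum_{v\in J}\frac{u\,\Omega_v}{2\rho}\ge n'':=\frac{\tau_2Ru}{2\rho}.
\]
The number $b=2LR/n''$ depends only on $\varepsilon$, and $rbn''=R_1n$. Apply Lemma \ref{grow} to these $w$, with $n''$ in place of $n$ and $\Xi=\Lambda\Omega$. It shows that passing from $\log J_n$ to $\log J_{R_1n}$ costs on average at most a constant $C_\varepsilon$, plus error terms.

For all other $w$ apply Lemma \ref{grow} to a window realizing $J_n(w)$, with $b=b_0$ and $\Xi=0$. Each of them costs $2\log R_1$, and there is a further average cost $C$, plus error terms. By Lemma \ref{sqrt} we have $C_\varepsilon+C\le\tau\log R_1$ when $d$ is large. The error terms add up to $o(\log N)$, because $\sum\kappa(2^k)^{-24}$ converges and the scales lie between $N^{1/2}$ and $N/(\log N)^3$.
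\end{proof}

\begin{lemma}\label{descend} Assume that $d$ is as in Lemma \ref{potential}, that $\alpha\ge7\varepsilon/8$, and that for infinitely many $N$ we have $\pi(n)\le\tau$ at all scales. Then there is a configuration of order $m$ and exponent $\alpha+\varepsilon\lambda/4$.
\end{lemma}
\begin{proof} Let $n$ be the largest scale and $z$ a good point satisfying (C3). In each lateral ball of radius $N$ making up $\Sigma(N)$, the $w$ with $J_n(w)<A^+$ have density at most $\tau/4$. Otherwise Lemma \ref{standard} would give a window $g+\theta N\omega$ of information $O((\log N)^{3r}A^+)<N^\alpha$. Thus $\Phi(n)\ge\log A^+-(\tau/4+o(1))\lambda\log N$.

Now let $n=N^{1-\lambda}$. Lemma \ref{potential} gives $\Phi(n)\ge\log A^+-6\tau\lambda\log N$. So with probability at least $\frac12$ we have $J_n\ge A^+N^{-12\tau\lambda}\ge4N^{\alpha-\varepsilon\lambda/2}>A$. Choose $w$ such that this holds, and $(z,w)$ is clean, for a set of $z$ of measure at least $\frac14$. Condition $\nu$ on this set.

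Put $N'=4n/\theta$ and choose $\gamma\in\Gamma$ within $O(1)$ of $w$. For $g\in\gamma+\Sigma(N')$, the window $g+\theta N'\omega$ lies above $w+g_0+n\omega$ for some $g_0\in V_0$ with $\|g_0\|\le N'$. The latter is an $(n,b_0)$-window at $w$. Multiply the conditioned measure and the $y_i$ by $\gamma$. Then (C3) holds at $N'$ with exponent $\alpha+\varepsilon\lambda/4$, since $(\alpha+\varepsilon\lambda/4)(1-\lambda)<\alpha-\varepsilon\lambda/2$. Cleanness gives (C1) and (C2).
\end{proof}

\begin{lemma}\label{ascend} Assume that for infinitely many $N$ there is a scale with $\pi(n)>\tau$. Then there is a configuration of order $m+1$ and exponent $\alpha-\lambda$.
\end{lemma}
\begin{proof} Choose $w$ such that $(z,w)$ is split and clean for a set of $z$ of measure at least $\tau/2$. After rounding the windows and $G$ there are $N^{O(1)}$ possibilities for the data in \eqref{split}. So we may fix the data, and condition on one joint atom of $\cF$, in such a way that the set $\cG$ of clean points satisfying \eqref{split} up to $O(1)$ has conditional measure at least $N^{-O(1)}$. All measures in the next paragraph are conditional on this atom.

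The set $\cG$ meets at most $O(e^G)$ atoms of $H_j$. The joint atoms of $H_U$ which it meets have measure $O(e^{-5G})$. At least half of $\cG$ lies in joint atoms of $H_U^+$ in which $\cG$ has relative measure at least $N^{-O(1)}$. By the last inequality in \eqref{split}, each $z$ in this half has a partner $z'\in\cG$ in the same joint atom of $H^+_U$ with $z'-z\notin X(H_j^-)$. Fix the most popular pair of $H_j$-atoms of $z$ and $z'$. The points $z$ that remain have measure at least $N^{-O(1)}e^{-2G}$, so they meet at least $e^{2G}$ joint atoms of $H_U$. Since $H_i$ is the join of the two windows $D_0\vee(c\pm g_i)$, one of these at most $40$ windows has at least $e^{G/21}$ atoms containing such points. Changing the sign of $g_i$ if necessary, we obtain an $i\in U$ and at least $e^{G/25}$ pairs $(z_k,z_k')$ in $\cG$ such that
\begin{itemize}
\item $z_k'-z_k$ vanishes on $H_i^+$ but not on $H_j^-$,
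\item $z_k-z_l$ and $z_k'-z_l'$ vanish on $H_j$, and
\item $z_k-z_l$ does not vanish on $D_0\vee(c+g_i)$ when $k\ne l$.
\end{itemize}
Put $y=z_1'-z_1$. The element $z_k'-z_k-y$ vanishes on both $H_i^+-O(1)$ and $H_j-O(1)$, and hence on $(H_i^+\vee H_j)-O(1)$.

Let $\xi$ be the lift of $y$ covering $H_i^+$. As it does not cover $H_j^-$, there is a place $o$ at which $t_o=T(\xi)_o-c_o$ satisfies
\[
\max(\Lambda\omega_o,\rho|g_{i,o}|)\le t_o<\tfrac12|g_{j,o}| .
\]
Change the sign of $g_j$ so that $g_{j,o}>0$. Put $N'=\Lambda/20$ and $x=c+4g_i+\frac34g_j$, and choose $\gamma\in\Gamma$ within $O(1)$ of $x$. Let $g\in\gamma+\Sigma(N')$, so that $|g-x|\le\Lambda\omega/10$, and let $D=g+\theta N'\omega$.

We claim that neither $y$ nor any $z_k-z_l$ with $k\ne l$ vanishes on $D$. First, $(D-D_0)^+\le4|g_i|+|g_j|$, whence
\[
\deg(D\wedge D_0)\ge\theta N'-\Lambda/(2\rho)=\tfrac9{10}\theta N' .
\]
So a lift covering $D$ must be the lift which covers $D_0$. For $y$ this is $\xi$, but
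\[
D_o-c_o\ge\big(\tfrac32-\tfrac4\rho-\tfrac1{10}\big)t_o>t_o .
\]
For $z_k-z_l$ it is a lift $\xi'$ covering $H_j$ but not $c+g_i$. Thus there is a place $o'$ at which $t'=T(\xi')_{o'}-c_{o'}$ satisfies $\max(\Lambda\omega_{o'},|g_{j,o'}|)\le t'<g_{i,o'}$. Then $D_{o'}-c_{o'}\ge(4-\frac34-\frac1{10})t'>t'$. This proves the claim.

Let the new measure be uniform on the points $\gamma z_k$, and let the new points be $\gamma y_1,\dots,\gamma y_m,\gamma y$. The claim gives (C2) for $\gamma y$. It also gives (C3), because $G/25\ge A/(25|P|)\ge(N')^{\alpha-\lambda}$. Cleanness gives (C2) for the old points. Finally,
\[
g+N'\omega\le c+\big(\tfrac34+\tfrac4\rho+\tfrac3{20}\big)\max(|g_j|,\rho|g_i|,\Lambda\omega)\le(H_i^+\vee H_j)-\Lambda\omega/20 .
\]
Hence $z_k+y-z_k'$ vanishes on $g+N'\omega$ for all $g\in\gamma+\Sigma(N')$. As $t=o(N')$, the values of $\beta_t$ at $\gamma'(z_k+y+y_S)$ and $\gamma'(z_k'+y_S)$ differ by $o(1)$, uniformly for $\gamma'\in\Gamma\cap(\gamma+\Sigma(N'))$. Both $z_k$ and $z_k'$ are clean, so (C1) follows.
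\end{proof}

\begin{prop}\label{none} There is a $d(\varepsilon)$, depending only on $\varepsilon$, such that for $d\ge d(\varepsilon)$ and all $a$ and $\zeta$ there is no configuration of order $0$ and exponent $\varepsilon$.
\end{prop}
\begin{proof} Let $d$ be as in Lemma \ref{potential}, and let $\alpha_m\le1$ be the supremum of the exponents of configurations of order $m$. Assume that $\alpha_m\ge\varepsilon$. Given $\lambda$, take a configuration of order $m$ with exponent $\alpha\ge\alpha_m-\varepsilon\lambda/8$. The conclusion of Lemma \ref{descend} would contradict the definition of $\alpha_m$. So Lemma \ref{ascend} applies, and $\alpha_{m+1}\ge\alpha_m-2\lambda$. Letting $\lambda\to0$ we get $\alpha_{m+1}\ge\alpha_m$. If $\alpha_0\ge\varepsilon$ there are therefore configurations of all orders, contrary to Lemma \ref{cube}.
\end{proof}

\section{Measures and traces}\label{final}

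\begin{thm}\label{main} For every $\varepsilon>0$ there is a number $d$ with the following property. Let $q_1,\dots,q_d\ge2$ be multiplicatively independent integers. Let $\mu$ be a Borel probability measure on $\T$ which is invariant under multiplication by each $q_i$, and assume that almost none of its ergodic components is Lebesgue measure. Then for every $\delta>0$ and all large $N$ there is a set of $\mu$-measure at least $1-\delta$ which is a union of at most $\exp(N^\varepsilon)$ intervals of length $e^{-N}$.
\end{thm}
\begin{proof} We take $d=d(\varepsilon)$ from Proposition \ref{none} and prove the statement with $2\varepsilon$ in place of $\varepsilon$. The conclusion passes to countable convex combinations. It also passes to $\mu$ from the image of $\mu$ under multiplication by a non-zero integer. Almost every ergodic component has a non-zero Fourier coefficient at a non-zero frequency. We may therefore assume that there are $a>0$ and $\zeta$ such that almost every component $\mu'$ satisfies $\operatorname{Re}\zeta\int e^{2\pi ix}\,d\mu'\ge2a$. Let $\nu$ be the invariant measure on $X$ corresponding to $\mu$. By the mean ergodic theorem $\int\beta_t\,d\nu\to0$ as $t\to\infty$.

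With probability $1-o(1)$ there is a $g\in\Sigma(N)$ with $I_z(g+\theta N\omega)\le2N^\varepsilon$. Indeed, if the complementary event had measure bounded below along a subsequence, then $\nu$ conditioned on it, with $t=\log N$, would be a configuration of order $0$ and exponent $\varepsilon$.

Put $n=\theta N$ and $b=4/\theta$. By $\Gamma$-invariance, at any given $w\in V$ there is, with probability $1-o(1)$, an $(n,b)$-window of information at most $2N^\varepsilon$. Apply Lemma \ref{standard} with $A=N^\varepsilon$, $\tau=\delta/2$ and $L=K(\delta/2,b)n$. By Fubini's theorem there is a $w$ such that $I_z(w+\theta(\delta/2)L\omega)=O(N^\varepsilon)$ with probability at least $1-\delta$. Translate by an element of $\Gamma$ within $O(1)$ of $w$ and use that $\omega\ge\frac121_\infty$. We find a constant $c>0$ such that
\[
\mu\big([x-e^{-cN},x+e^{-cN}]\big)\ge\exp(-O(N^\varepsilon))
\]
for all $x$ in a set of measure at least $1-\delta$. This set is covered by $\exp(O(N^\varepsilon))$ intervals of length $e^{-cN}$.
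\end{proof}

\begin{cor}\label{frostman} For every $\varepsilon>0$ there is a $d$ such that Lebesgue measure is the only probability measure $\mu$ on $\T$ which is invariant under $d$ multiplicatively independent integers and satisfies
\[
\mu(I)\le\exp\big(-(\log(1/|I|))^\varepsilon\big)
\]
for all short intervals $I$.
\end{cor}
\begin{proof} Apply Theorem \ref{main}, with $\varepsilon/2$, to the part of $\mu$ which comes from the components other than Lebesgue measure. It must be zero.
\end{proof}

\begin{cor}\label{infinite} Let $S\subseteq\mathbb N$ be a multiplicative semigroup of infinite rank, and $\mu$ an $S$-invariant probability measure on $\T$ which is singular to Lebesgue measure. For every $\delta>0$ a set of measure $1-\delta$ can be covered by $\exp(N^{o(1)})$ intervals of length $e^{-N}$.
\end{cor}
\begin{proof} A singular measure has no Lebesgue component for any finitely generated subsemigroup, so Theorem \ref{main} applies for every $\varepsilon$.
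\end{proof}

Let $u$ be the unitary in $C(X)\rtimes\Gamma=C^*(\Z[1/q]\rtimes\Gamma)$ corresponding to $1\in\Z[1/q]$.

\begin{cor}\label{traces} Let $\varepsilon$ and $d$ be as in Theorem \ref{main}, and let $\phi$ be an extremal trace state on $C^*(\Z[1/q]\rtimes\Gamma)$ other than the canonical trace. For $\delta>0$ and all large $N$, the spectral projection of $\pi_\phi(u)$ corresponding to some union of at most $\exp(N^\varepsilon)$ arcs of length $e^{-N}$ has trace at least $1-\delta$.
\end{cor}
\begin{proof} We use Theorem 6.4 in \cite{CT} with $\beta=0$. It shows that $\phi|_{C(X)}$ is an ergodic measure, and that the extremal traces extending it are labelled by the characters of the annihilator of the Connes spectrum. Here the annihilator is the group of elements acting trivially almost everywhere. Every $\gamma\ne1$ has finitely many fixed points in $X$, so for Haar measure this group is trivial and the canonical trace is the only extension. Hence the spectral measure of $u$ is ergodic and is not Lebesgue measure, and Theorem \ref{main} applies.
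\end{proof}

\begin{remark} Furstenberg's conjecture predicts that the ergodic measures in Theorem \ref{main} have finite support, already for $d=2$. We have not proved this for any $d$. Our $d$ is large and tends to infinity as $\varepsilon\to0$. Since the exceptional scales in Proposition \ref{roth} cannot be located, the proof does not say how large $N$ must be.
\end{remark}

\begin{example} Let $p_1,\dots,p_{3d}$ be distinct primes and set $q_j=\prod_{i=1}^{3d}p_i^{\,i^{j-1}}$ for $j=1,\dots,d$. The exponent of $p_i$ in an element $\gamma\ne1$ of $\Gamma$ is a non-zero polynomial in $i$ of degree less than $d$. So the $q_j$ are multiplicatively independent, and each $\gamma\ne1$ involves more than $2d$ of the primes. In particular, any two non-trivial elements of $\Gamma$ have a prime in common, and no change of generators or passage to a subgroup produces a coprime pair. Nonetheless Theorem \ref{main} and Corollary \ref{traces} apply, with the same $d$ as for the first $d$ primes.
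\end{example}

\begin{thebibliography}{BLMV}
\bibitem[BLMV]{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.
\bibitem[BS]{BS} C. Bruce and E. Scarparo, \emph{A tracial characterization of Furstenberg's $\times p,\times q$ conjecture}, arXiv:2304.04456.
\bibitem[BJ]{BJ} P. Burton and K. Juschenko, \emph{Rudolph--Johnson without dynamics: endomorphic rigidity on the circle}, arXiv:2610.07317.
\bibitem[CT]{CT} J. Christensen and K. Thomsen, \emph{KMS states on crossed products by abelian groups}, arXiv:2006.14443.
\bibitem[CK]{CK} V. Cyr and B. Kra, \emph{Free ergodic $\mathbb Z^2$-systems and complexity}, arXiv:1602.03439.
\bibitem[EF]{EF} M. Einsiedler and A. Fish, \emph{Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb T$}, arXiv:0804.3586.
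\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.
\bibitem[E]{E} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.
\bibitem[EvF]{EvF} J.-H. Evertse and R. G. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. 177 (2013), 513--590.
\bibitem[FW]{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.
\bibitem[F]{F} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.
\bibitem[H]{H} M. Hochman, \emph{Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy}, arXiv:2609.21481.
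\bibitem[HW]{HW} H. Huang and J. Wu, \emph{Ergodic invariant states and irreducible representations of crossed product $C^*$-algebras}, arXiv:1505.06633.
\bibitem[J]{J} A. Johnson, \emph{Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. 77 (1992), 211--240.
\bibitem[LW]{LW} M. Laca and J. M. Warren, \emph{Phase transitions on $C^*$-algebras arising from number fields and the generalized Furstenberg conjecture}, arXiv:1801.07802.
\bibitem[N]{X} \emph{Nonconcentration for circle endomorphisms and lacunary Kazhdan sets}, arXiv:2612.50253.
\bibitem[R]{R} D. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems 10 (1990), 395--406.
\bibitem[S]{S} W. M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.
\end{thebibliography}

\end{document}
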